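\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}\newcommand{\N}{\mathcal N}\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diam}{diam}
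\DeclareMathOperator{\Val}{Val}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\title[Density and Type I curvature bounds]{Finite-Time Singularities of the K\"ahler--Ricci Flow: Density and Type I Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Jian and Song proved that a K\"ahler--Ricci flow collapsing a Fano bundle has Type I curvature if the fibre is K\"ahler--Einstein. We remove the bundle hypothesis. Near a K-semistable fibre of any Fano fibration, every Type I blow-up is the product of flat space with the K-polystable degeneration of the fibre, and the curvature is Type I if and only if that degeneration is smooth. We also prove the Feldman--Ilmanen--Knopf conjecture in every dimension, with no Type I assumption. Both results rest on a formula for all finite-time singularities, which expresses the limiting Nash entropy through the weighted volume of Sun and Zhang.
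\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The analytic minimal model program of Song and Tian \cite{ST} predicts that the singularities of the K\"ahler--Ricci flow are governed by the contractions of algebraic geometry. At the first singular time one may ask how fast the curvature blows up, and whether the contraction alone determines the singularity model. We answer both questions near K-semistable fibres and near a class of isolated contractions, and we compute the entropy of the model in general.

Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$, and let
\begin{equation}\label{flow}
 \partial_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,\qquad 0\le t<T<\infty,
\end{equation}
be a maximal solution. There is a holomorphic map $\Phi:X\to Y$ with connected fibres, onto a normal compact K\"ahler space, such that
\[
 [\omega_0]-2\pi Tc_1(X)=\Phi^*[\theta_Y]
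\]
for a K\"ahler form $\theta_Y$. This is Kawamata's theorem for rational classes and a theorem of Hacon and Xie in general; see \cite[Section~1]{JSII}. We assume $\dim Y>0$ and write $F_q$ for the fibre over $q$.

Jian, Song and Tian \cite{JST} conjectured that
\begin{equation}\label{typeIscalar}
 |R|\le\frac C{T-t},\qquad \diam_{(X,g(t))}F_q\le C\sqrt{T-t}.
\end{equation}
Jian and Song proved this for Fano bundles in \cite{JSB}, and then for all flows in \cite{JSI,JSII}. The estimates \eqref{typeIscalar} do not control the full curvature tensor, and they do not identify the blow-up limits. For the limits there is the following prediction of Sun and Zhang \cite[Conjectures~6.4 and~6.8]{SZ}, which is stated as open in \cite[Conjecture~1.3]{JSII}.

\begin{conjecture}\label{conj}
The tangent flow of \eqref{flow} over $q\in Y$ is unique. It is the K\"ahler--Ricci shrinker on the K-polystable degeneration of the germ of $\Phi$ at $q$, obtained from the valuation that minimizes the weighted volume.
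\end{conjecture}

For Fano manifolds this is the work of Chen--Sun--Wang, Dervan--Sz\'ekelyhidi and Han--Li \cite{CSW,DeSz,HL}. The algebraic degeneration was constructed in \cite{HMQWZ}, and Hallgren and Zhang \cite{HZ} showed that tangent flows are polarized Fano fibrations. The Type I bound
\begin{equation}\label{typeI}
 |\Rm|\le\frac C{T-t}
\end{equation}
is known on surfaces \cite{CHM,CCHZ,XZ2} and under Calabi symmetry \cite{JST}. It is also known for Zariski locally trivial bundles whose fibre is K\"ahler--Einstein \cite[Theorem~1.2]{JSB}, and it is announced in \cite{JSB} for bundles with soliton fibre. The proofs for bundles start from horizontal estimates in a product chart, so they do not apply when the complex structure of the fibres varies.

\subsection{Type I bounds near K-semistable fibres}
A K-semistable $\Q$-Fano variety has a unique K-polystable degeneration \cite{LWX}. A K\"ahler--Einstein manifold is its own K-polystable degeneration.

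\begin{theorem}\label{thm:fibre}
Suppose that $m=\dim Y<n$, that $q$ is a smooth point of $Y$ over which $\Phi$ is flat, and that $F_q$ is a K-semistable $\Q$-Fano variety. Let $S$ be its K-polystable degeneration.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
\item For any $y_i\to q$ and $\tau_i\searrow0$, the flows $\tau_i^{-1}\omega(T+\tau_ia)$, $a<0$, based on $F_{y_i}$, converge to
\[
 \bigl(\C^m\times S,\ \omega_{\mathrm{Euc}}+(-a)\omega_S\bigr),\qquad \Ric(\omega_S)=\omega_S .
\]
The convergence is in Bamler's sense and is smooth on the regular part.
\item If $S$ is smooth, there is a neighbourhood $B$ of $q$ such that \eqref{typeI} holds on $\Phi^{-1}(B)$, and the intrinsic diameters satisfy
\[
 C^{-1}\sqrt{T-t}\le\diam(F_y,g(t)|_{F_y})\le C\sqrt{T-t},\qquad y\in B.
\]
\item If $S$ is singular, \eqref{typeI} fails on every neighbourhood of $F_q$.
\end{enumerate}
\end{theorem}

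Nothing is assumed about the other fibres or the initial metric, and $X$ need not be projective. Since $Y$ is compact, we obtain the following extension of \cite[Theorem~1.2]{JSB}.

\begin{corollary}
If $\Phi$ is a submersion whose fibres admit K\"ahler--Einstein metrics, then \eqref{typeI} holds on $X$.
\end{corollary}

Both alternatives of the theorem can occur in one flow. Let $X\subset\PP^3\times\PP^1$ be a general pencil of cubic surfaces. Smooth and nodal cubics are K-stable \cite{OSS}. Hence every flow that collapses $X$ onto $\PP^1$ is Type I near each smooth fibre and Type II near each singular one.

\subsection{Type I bounds for isolated contractions}
A complete noncompact K\"ahler--Ricci shrinker $Z_*$ is \emph{asymptotically conical} if its curvature decays quadratically. It is then a resolution of a K\"ahler cone \cite[Theorem~A]{CDS}. Let $E_*$ denote the preimage of the vertex.

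\begin{theorem}\label{thm:cone}
Let $Z_*$ be a nonflat asymptotically conical K\"ahler--Ricci shrinker with $H^1(Z_*,TZ_*)=0$. Suppose that the germs $(X,F_q)$ and $(Z_*,E_*)$ are biholomorphic. Then \eqref{typeI} holds near $F_q$, and the flows $\tau^{-1}\omega(T+\tau a)$, based on $F_q$, converge smoothly to the flow of $Z_*$ as $\tau\searrow0$.
\end{theorem}

The total space of $\OO(-k)^{\oplus r}\to\PP^p$, with $1\le kr\le p$, carries such a shrinker \cite{FIK,Li}. Its group $H^1(T)$ vanishes because $H^1(\PP^p,T\PP^p(ki))=H^1(\PP^p,\OO(ki-k))=0$ for $i\ge0$. So the theorem covers the standard flipping contractions as well as smooth blow-downs to a point. In the latter case the curvature stays bounded away from the exceptional divisors \cite{SW}, and we obtain the conjecture of Feldman, Ilmanen and Knopf \cite{FIK}.

\begin{corollary}
If $\Phi$ is the blow-up of a compact K\"ahler manifold at finitely many points, then \eqref{typeI} holds on $X$. The tangent flow along each exceptional divisor is the Feldman--Ilmanen--Knopf shrinker on $\OO_{\PP^{n-1}}(-1)$.
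\end{corollary}

This was known for $n=2$ \cite{CHM,CCD}. In higher dimensions Xu and Zhang \cite{XZ1} identified the limit under the assumption \eqref{typeI}.

\subsection{The density formula}
Let $\Theta(q)$ be the limiting Nash entropy over $q$. This is the common entropy of all tangent flows there. Put $L=-K_X$ and $R_k=(\Phi_*L^k)_q$. Let $\Val_q$ be the set of real valuations $w$ centred on $F_q$ with log discrepancy $A(w)<\infty$. Following \cite[Section~4]{SZ}, define
\begin{equation}\label{Wdef}
 \W_k(w)=\frac{e^{A(w)}}{k^n}\sum_\lambda e^{-\lambda/k}\dim\gr_w^\lambda R_k,\qquad
 \W(w)=\liminf_{k\to\infty}\W_k(w).
\end{equation}
The \emph{weighted volume} of the germ is $\W(q)=\inf_{\Val_q}\W$. It equals $e^n$ where $\Phi$ is a local isomorphism.

\begin{theorem}\label{thm:density}
For every flow \eqref{flow} and every $q\in Y$,
\[
 \Theta(q)=\log\W(q)-n .
\]
The infimum defining $\W(q)$ is attained. In particular, $\Theta(q)$ depends only on the germ of $\Phi$ and not on the initial metric.
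\end{theorem}

\begin{remark}
Theorem~\ref{thm:density} is the numerical part of Conjecture~\ref{conj}. We do not prove the whole conjecture. The tangent flow itself is identified only for the germs in Theorems~\ref{thm:fibre} and~\ref{thm:cone}. K-unstable fibres and blow-downs to centres of positive dimension are not covered.
\end{remark}

The upper bound for $\Theta(q)$ localizes an inequality of Dervan and Sz\'ekelyhidi \cite{DeSz}. The Ding functional is replaced by an extremal problem for holomorphic functions near $F_q$, whose convexity is proved in the manner of \cite{BL,GZ}. For the lower bound we measure the decay of anticanonical sections, as in \cite{DS,CSW}. Perelman's Harnack inequality turns out to control the trace of their evolution, so no analysis on a singular limit is needed here.

For Theorem~\ref{thm:fibre}, the density formula takes the place of the horizontal estimates of \cite{JSB}. From that paper we borrow the treatment of moving base points, the comparison of entropy with fibre volume, and the use of separatedness. Theorem~\ref{thm:cone} is proved by deforming the initial metric, an idea that Tian and Zhu \cite{TZ} used on Fano manifolds.

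Section~\ref{sec:pre} fixes notation and recalls known results. Sections~\ref{sec:upper} and~\ref{sec:lower} prove Theorem~\ref{thm:density}. Section~\ref{sec:split} splits the limits near a K-semistable fibre. Theorems~\ref{thm:fibre} and~\ref{thm:cone} are proved in Sections~\ref{sec:fibre} and~\ref{sec:cone}.

\section{Preliminaries}\label{sec:pre}

We normalize $T=1$ and put $\tau=1-t=e^{-s}$. A time slice is labelled by either $t$ or $s$. Functions on $Y$ are identified with their pullbacks, and $\theta=\Phi^*\theta_Y$.

\subsection{The Ricci potential}
Let $g=2\omega(\cdot,J\cdot)$, so that $\partial_tg=-2\Ric$ and $\Delta=\tr_\omega\ddc$. Put
\[
 \Box=\partial_t-\Delta,\qquad dv_t=\frac{\omega(t)^n}{(2\pi\tau)^nn!}.
\]
A volume form $\Omega$ is a Hermitian metric on $L$ with curvature $\Ric(\Omega)$. We write $|\sigma|_\Omega$ for the norm of a section of $L^k$, and $|\sigma|$ if $\Omega=dv_t$. The volume form $(\sum|\sigma_j|_\Omega^2)^{-1/k}\Omega$ does not depend on $\Omega$. It is denoted by $[\sum|\sigma_j|^2]^{-1/k}$.

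By \cite[Proposition~2.1]{JSII} there is a smooth function $U$ with
\begin{gather}
 \ddc U=\omega-\theta-\tau\Ric(\omega),\qquad \partial_tU=n-\tau R,\qquad \Box U=\tr_\omega\theta,\label{U}\\
 |U|\le C,\qquad \omega\ge c\theta,\qquad R\ge-C.\label{basic}
\end{gather}
The bounds \eqref{basic} come from the maximum principle and are uniform over compact families of initial data. We use \eqref{typeIscalar}, which is \cite[Theorem~1.1]{JSI} and \cite[Theorem~1.1]{JSII}, only for one flow at a time.

Fix $q$. Embed a neighbourhood of $q$ as a closed analytic subset of $\{|z|<4\}\subset\C^M$, with $q=0$. We may arrange that $\theta_Y=\ddc\rho$ with $c|z|^2\le\rho\le C|z|^2$. Put $D_r=\Phi^{-1}\{|z|<r\}$ and $D=D_1$. These domains are weakly pseudoconvex. On $D_3$ set
\[
 V=U+\rho,\qquad \Omega_t=e^{-V/\tau}dv_t,\qquad\text{so that}\qquad \Box V=0,\quad \Ric(\Omega_t)=\omega/\tau .
\]
By \eqref{typeIscalar} there is a continuous function $\psi$ with
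\begin{equation}\label{psi}
 |V-\psi|\le C\tau,\qquad \tau^Cdv_0\le dv_t\le C\tau^{-n}dv_0 .
\end{equation}
The functions $\tau\log(\Omega_0/\Omega_t)$ converge uniformly to $\psi$, and their complex Hessians are at least $-\tau\omega_0$. So $\psi$ is plurisubharmonic, and hence constant on each fibre. We add a constant to $U$ so that $\psi=0$ on $F_q$.

\subsection{Conjugate heat flows}
We recall three facts from \cite[Lemma~2.7, Corollary~3.8, Theorem~7.2]{BamH}. The $W_1$-distance between two conjugate heat flows is nondecreasing in time. The kernel $\nu_{x,t';t}$ has variance at most $H(t'-t)$, with $H=H(n)$, and so has a \emph{centre} $p$ with $\int d_t(p,\cdot)^2d\nu_{x,t';t}\le H(t'-t)$. Its density is at most
\begin{equation}\label{gauss}
 C(t'-t)^{-n}\exp\bigl(-d_t(p,\cdot)^2/C(t'-t)\bigr).
\end{equation}

\begin{lemma}\label{lem:heat}
For each $y\in Y$ there is a unique conjugate heat flow $\mu^y_t=e^{-f}dv_t$ whose variance tends to zero and for which $\Phi_*\mu_t^y\to\delta_y$ as $t\to1$. It depends continuously on $y$ and on the initial data. For all $x\in F_y$,
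\begin{equation}\label{fbounds}
 f(x,t)\le C,\qquad f(\cdot,t)\ge \frac{d_t(x,\cdot)^2}{C\tau}-C .
\end{equation}
\end{lemma}
\begin{proof}
For smooth $\chi$ on $Y$, \eqref{basic} gives $|\Delta\chi|\le C_\chi$. So any limit $\mu$ of kernels $\nu_{x,t_j}$, with $x\in F_y$ and $t_j\to1$, has variance at most $H\tau$ and satisfies $|\int\chi\,d\mu_t-\chi(y)|\le C_\chi\tau$. This proves existence.

Conversely, a flow with the two stated properties is a limit of kernels $\nu_{x_j,t_j}$ with $x_j\to x\in F_y$. By \eqref{typeIscalar}, the constant curve at $x_j$ has bounded reduced length. Perelman's comparison \cite[Corollary~9.5]{Per} then gives $f(x,t)\le C$. By \eqref{gauss}, $x$ lies within $C\sqrt\tau$ of a centre. The diameter bound in \eqref{typeIscalar} now shows that two such flows have $W_1$-distance at most $C\sqrt\tau$, so they coincide. This proves uniqueness and \eqref{fbounds}. The two bounds of the first paragraph are uniform in the data and pass to limits, so uniqueness implies continuity.
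\end{proof}

If $|z(y)|\le\frac12$, then \eqref{basic} and \eqref{fbounds} give
\begin{equation}\label{tail}
 f\ge\frac{\min\{|z-z(y)|,1\}^2}{C\tau}-C,
\end{equation}
where the minimum is $1$ outside the chart. So the mass of $\mu_t^y$ outside a fixed neighbourhood of $F_y$ is $O(e^{-c/\tau})$.

Perelman's Harnack inequality \cite[Section~9]{Per} passes to $\mu^y$. It reads $\tau(2\Delta f-|\nabla f|^2+R)+f\le2n$, and it implies
\begin{equation}\label{harnack}
 \Box(\tau f)\ge-n,\qquad \int_Xe^{f/2}d\mu_t^y\le C .
\end{equation}
The first inequality follows from the conjugate heat equation. For the second, integrate the Harnack inequality against $e^{\beta f}d\mu_t^y$ to get $\partial_\beta\log\int e^{\beta f}d\mu_t^y\le C$ for $0\le\beta\le\frac12$.

The Nash entropy $\N_y(\tau)=\int f\,d\mu_t^y-n$ increases to a limit $\Theta(y)\le0$ as $\tau\searrow0$.

\subsection{Shrinking limits}\label{sec:limits}
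Consider a sequence of flows on $X$ with singular time $1$ and contraction $\Phi$, points $y_i\in Y$, and scales $\tau_i\searrow0$. Suppose that
\begin{equation}\label{pinch}
 \N_{y_i}(b\tau_i)\longrightarrow\Theta\qquad\text{for every }b>0 .
\end{equation}
Then the rescaled flows, with the measures $\mu^{y_i}$, subconverge to the self-similar flow of a singular shrinker $Z$; see \cite[Theorems~2.5, 2.14, 2.18]{BamS} and \cite[Section~9]{BamC}. Those results concern kernels based at points, which approximate $\mu^{y_i}$ arbitrarily well. We use the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item The regular set $Z_\reg$ is connected and has full measure, and $Z$ is its metric completion. The data $g,J,f$ converge smoothly on the regular spacetime. A region of bounded geometry and definite mass converges into the regular spacetime.
\item At time $a=-1$ the potential $f$ is proper, $\int f\,d\mu=\Theta+n$, and
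\begin{equation}\label{soliton}
 \Ric+\nabla^2f=\tfrac12g,\qquad \Delta f-|\nabla f|^2=\Theta+n-f .
\end{equation}
\item By \cite[Theorems~A and~B]{HZ}, $Z$ is a normal klt variety with smooth locus $Z_\reg$, and its K\"ahler form has bounded local potentials. It is projective over an affine variety, with $-K_Z$ relatively ample.
\end{enumerate}

The next observation is the argument of \cite[Proposition~8.11]{JSB}.

\begin{lemma}\label{lem:dini}
Suppose that the initial data converge smoothly, that $y_i\to y$, and that $\Theta(y_i)$, computed in the $i$-th flow, is at most the value $\Theta(y)$ in the limit flow. Then \eqref{pinch} holds with $\Theta=\Theta(y)$ for all $\tau_i\searrow0$.
\end{lemma}
\begin{proof}
For fixed $r$ and large $i$ we have $\N_{y_i}(r)\le\N_{y_i}(b\tau_i)\le\Theta(y)$. By Lemma~\ref{lem:heat}, $\N_{y_i}(r)\to\N_y(r)$. Now let $r\searrow0$.
\end{proof}

\subsection{Valuations}
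The bundle $L$ is $\Phi$-ample. So the germ of $X$ along $F_q$ is a regular projective scheme over the excellent ring $\OO_{Y,q}$, and the theory of \cite[Section~5]{JM} applies to its valuations. We need three facts.
\begin{itemize}[leftmargin=2em]
\item If $E_1,\dots,E_l$ are the components through the centre of $w$ on a log resolution, then $\sum w(E_i)A(E_i)\le A(w)$, with equality for monomial $w$.
\item If $(X,\Gamma)$ is log canonical near $F_q$, then $w(\Gamma)\le A(w)$.
\item The function $A$ is lower semicontinuous.
\end{itemize}
Let $\m$ be the maximal ideal at $q$. For $w\in\Val_q$ we have $w(\m)>0$, so each subspace $\{w\ge\lambda\}$ of $R_k$ has finite codimension. By Cartan's Theorem B, $H^0(D_3,L^k)$ maps onto $R_k/\m^NR_k$ for every $N$.

\section{The upper bound for the density}\label{sec:upper}

We first construct a holomorphic function that normalizes $\Omega_t$ near $F_q$, with a sharp bound on the resulting mass. Jensen's inequality then compares this mass with the Nash entropy. For $0<p\le1$ and a positive volume form $\Omega$ on $\overline D$, put
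\[
 M_p(\Omega)=\inf\Bigl\{\int_D|h|^{2p}\,\Omega:\ h\in\OO(D),\ h|_{F_q}=1\Bigr\}.
\]
Fix $w\in\Val_q$ and a number $W>\W(w)$.

\begin{lemma}\label{lem:convex}
Let $\sigma_1,\dots,\sigma_N\in H^0(D_2,L^k)$ be nonzero sections with no common zero on $\overline D$. Put $\lambda_j=w(\sigma_j)$ and $\Omega^r=[\sum e^{r\lambda_j}|\sigma_j|^2]^{-1/k}$. Then $M_p(\Omega^0)\le e^{rA(w)}M_p(\Omega^r)$ for $r\ge0$.
\end{lemma}
\begin{proof}
It suffices to show that the continuous function $\ell(r)=-\log M_p(\Omega^r)$ is convex and satisfies $\ell(r)\le rA(w)+C$ for $r\ge0$.

We use the optimal extension theorem \cite{GZ,ZZ} in the following form. Let $\Delta$ be a disc with centre $c$ and normalized area measure $d\alpha$. Let $(\Omega_\zeta)_{\zeta\in\Delta}$ be possibly singular volume forms on $D$ which define a metric with semipositive curvature current on $D\times\Delta$. Then each $h\in\OO(D)$ with $\int|h|^2\Omega_c<\infty$ extends to $H\in\OO(D\times\Delta)$ with
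\[
 \int_\Delta\int_D|H|^2\Omega_\zeta\,d\alpha\le\int_D|h|^2\Omega_c .
\]

Take $h$ with $h|_{F_q}=1$ and $I=\int|h|^{2p}\Omega^{\operatorname{Re}c}<\infty$. Following \cite{BP}, start with $H_0=h$, and let $H_{j+1}$ extend $h$ for the weight $|H_j|^{2p-2}\Omega^{\operatorname{Re}\zeta}$. By H\"older's inequality, the numbers $I_j=\iint|H_j|^{2p}\Omega^{\operatorname{Re}\zeta}d\alpha$ satisfy $I_{j+1}\le I^pI_j^{1-p}$. So $\limsup I_j\le I$. Each $H_j(\cdot,\zeta)$ is constant on $F_q$, and
\[
 \ell(\operatorname{Re}\zeta)\ge p\log|H_j(F_q,\zeta)|^2-\log\int_D|H_j(\cdot,\zeta)|^{2p}\Omega^{\operatorname{Re}\zeta}.
\]
Averaging over $\Delta$ gives $\int\ell\,d\alpha\ge-\log I_j$. Hence $\ell(\operatorname{Re}\zeta)$ is subharmonic, and $\ell$ is convex.

For the linear bound, take a log resolution of $\m\prod\sigma_j$. Let $E_1,\dots,E_l$ be the components through the centre of $w$, and put $a_i=w(E_i)$. Then $\lambda_j=\sum a_i\ord_{E_i}\sigma_j$, and some $E_i$ lies over $q$. Choose coordinates with $E_i=\{u_i=0\}$ at a general point of the stratum containing the centre. On the polydisc $\{|u_i|^2\le ce^{-a_ir},\ i\le l\}$, the pullback of $\Omega^r$ is at least $c\prod|u_i|^{2A(E_i)-2}$ times Lebesgue measure. Since $h=1$ on $\bigcap E_i$, the submean inequality gives
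\[
 \int_D|h|^{2p}\Omega^r\ge c\,e^{-r\sum a_iA(E_i)}\ge c\,e^{-rA(w)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
If $\tau'=1-t'=(1-\delta)\tau$ with $0<\delta\le\frac12$, then
\[
 M_{(1-\delta)p}(\Omega_t)\le e^{C\delta^2}\,W^\delta\,M_p(\Omega_{t'})^{1-\delta},
\]
with $C$ independent of $t,\delta,p$.
\end{lemma}
\begin{proof}
Fix $t$, and consider the holomorphic sections of $L^k$ on $D_2$ with the norm $\int|\sigma|_{\Omega_t}^2dv_t$. Since $\Ric(\Omega_t)=\omega/\tau$, their Bergman function is $k^n(1+o(1))$ uniformly on $\overline D$ as $k\to\infty$. This is Tian's peak section estimate \cite{Tian}, which needs only H\"ormander's theorem on the weakly pseudoconvex K\"ahler manifold $D_2$ \cite[Chapter~VIII]{Dem}.

Choose an orthonormal basis adapted to the closed subspaces $\{w\ge\lambda\}$. Keep finitely many of its elements $\sigma_j$, so that still $\sum|\sigma_j|_{\Omega_t}^2=k^n(1+o(1))$ on $\overline D$. In the notation of Lemma~\ref{lem:convex}, $\Omega^0=(1+o(1))\Omega_t$. Put
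\[
 G=\frac{\sum\lambda_j|\sigma_j|^2}{k\sum|\sigma_j|^2}.
\]
Two applications of Jensen's inequality give
\[
 \Omega^\delta\le e^{-\delta G}\Omega^0,\qquad
 e^{A(w)}\int_De^{-G}dv_t\le(1+o(1))\frac{e^{A(w)}}{k^n}\sum_je^{-\lambda_j/k}\le(1+o(1))\W_k(w).
\]
By H\"older's inequality,
\[
 \int_D|h|^{2p(1-\delta)}e^{-\delta G}\Omega_t\le
 \Bigl(\int_D|h|^{2p}e^{-V(t)/\tau'}dv_t\Bigr)^{1-\delta}\Bigl(\int_De^{-G}dv_t\Bigr)^\delta .
\]
Finally, \eqref{U} and $R\ge-C$ give
\[
 \log\frac{e^{-V(t)/\tau'}dv_t}{\Omega_{t'}}
 =\int_t^{t'}\bigl(n-(1-u)R\bigr)\Bigl(\frac1{\tau'}-\frac1{1-u}\Bigr)du\le C\delta^2 .
\]
Combine these estimates with Lemma~\ref{lem:convex} for $r=\delta$, and let $k\to\infty$ along a sequence with $\W_k(w)\to\W(w)$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\Theta(q)+n\le\log\W(q)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a function of small mass.} Fix $t<t_1<1$. Apply Lemma~\ref{lem:step} along finer and finer partitions of $[t,t_1]$, with exponent $p=\tau_1/(1-u)$ at time $u$. This gives
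\begin{equation}\label{ode}
 \tau\log M_{\tau_1/\tau}(\Omega_t)\le(\tau-\tau_1)\log W+\tau_1\log M_1(\Omega_{t_1}).
\end{equation}
To bound the last term, let $\chi(z)$ be supported in $\{|z|<r\}$ and equal to $1$ on $\{|z|\le r/2\}$. Solve $\bar\partial u=\bar\partial\chi$ on $D$ by H\"ormander's theorem, with weight $|z|^{-2n}\Omega_{t_1}$. Since $\omega\ge c\theta$,
\[
 \int_D|u|^2|z|^{-2n}\Omega_{t_1}\le C_r\,\Omega_{t_1}(D_r).
\]
The function $u$ is holomorphic near $F_q$, so it vanishes there. Testing with $h=\chi-u$ gives
\[
 \limsup_{t_1\to1}\tau_1\log M_1(\Omega_{t_1})\le-\inf_{D_r}\psi ,
\]
and the right side tends to zero with $r$. By \eqref{ode}, for every $t$ there are $p\le1$ and $h$ with
\begin{equation}\label{gauge}
 h|_{F_q}=1,\qquad\int_D|h|^{2p}\Omega_t\le e^{\tau}W .
\end{equation}

\emph{Step 2: comparison with the heat kernel.} Fix $t$ and take $p,h$ as in \eqref{gauge}. All constants below are independent of $t$. By \eqref{psi}, $\Omega_t\ge e^{-C/\tau}\Omega_0$. The submean inequality therefore gives $\tau p\log|h|^2\le C$ on $D_{3/4}$. For a large constant $\Lambda$, the function
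\[
 \beta=\max\{\tau p\log|h|^2,\ \Lambda(8|z|^2-1)\}
\]
is continuous and plurisubharmonic on $D_{3/4}$, is smooth outside $D_{1/2}$, and vanishes on $F_q$. Let $\eta(z)$ be a cutoff supported in $D_{3/4}$ and equal to $1$ on $D_{1/2}$. On $X\times[t,1)$ put
\[
 G=U+\eta(\rho-\beta)+\eta_1 .
\]
Here $\eta_1\ge0$ is a smooth function on $Y$ that vanishes on $D_{1/8}$ and is so large outside $D_{1/4}$ that $G\ge1$ there.

As distributions, $\Box G\ge-C$ on $X$, and $\Box G=\Delta\beta\ge0$ on $D_{1/8}$. Also $\int G\,d\mu_{t'}^q\to0$ as $t'\to1$, because $\psi=\beta=0$ on $F_q$. Hence \eqref{tail} gives $\int G\,d\mu_t^q\le Ce^{-c/\tau}$. If $\Lambda\ge2\sup|V|+2$, then \eqref{gauge} gives
\[
 \int_Xe^{-G(t)/\tau}dv_t\le e^\tau W+C\tau^{-n}e^{-1/\tau}.
\]
By Jensen's inequality,
\[
 \N_q(\tau)+n=\int f\,d\mu_t^q\le\frac1\tau\int G\,d\mu_t^q+\log\int e^{-G(t)/\tau}dv_t\le\log W+o(1).
\]
Let $t\to1$, and then let $W$ decrease to $\W(w)$.
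\end{proof}

\section{The lower bound for the density}\label{sec:lower}

We now produce a valuation from the rates at which sections of $L^k$ decay along the flow. The first task is to count the sections that decay slowly. This rests on a mean value inequality in which the heat kernel serves as the weight.

\begin{lemma}\label{lem:mean}
Let $f$ be the potential of $\mu^y$, where $|z(y)|\le\frac12$. Let $k\ge0$, $\kappa>0$, $0<b\le1$ and $\sigma\in H^0(D_3,L^k)$. Then on $D$, at time $s+b$,
\[
 |\sigma|^2e^{-\kappa e^{-b}f}\le e^{n(k+\kappa)b}\Bigl(\frac C{b^n}\int_D|\sigma|^2e^{-\kappa f}dv_s
 +C_{k,\kappa}\,e^{-c\kappa e^s}\sup_D|\sigma|^2_{dv_0}\Bigr).
\]
\end{lemma}
\begin{proof}
Since $\partial_t\log\omega^n=-R$, the Poincar\'e--Lelong formula gives $\Box\log|\sigma|^2\le nk/\tau$. Keep $s$ fixed and put $Q=|\sigma|^2\exp(-\kappa e^s\tau f)$ on the time interval from $s$ to $s+b$. By \eqref{harnack},
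\[
 \Box Q\le(nk/\tau+n\kappa e^s)Q .
\]
The coefficient has time integral at most $n(k+\kappa)b$. By \eqref{psi} and \eqref{tail}, the values of $Q$ on $\partial D$ are bounded by the last term in the statement. Compare $Q$ with the heat flow of $Q(\cdot,s)1_D$, and apply \eqref{gauss}.
\end{proof}

In the rest of this section $y=q$ and $\Theta=\Theta(q)$. For $k\ge1$ take $\kappa=(1-e^{-1/k})^{-1}$, so that $\kappa e^{-1/k}=\kappa-1$. Put $N_s(\sigma)=\int_D|\sigma|^2e^{-\kappa f}dv_s$. The lemma gives, with $C$ independent of $k$,
\begin{equation}\label{mv}
 |\sigma|^2e^{-(\kappa-1)f}\big|_{s+1/k}\le Ck^n\Bigl(N_s(\sigma)+C_ke^{-ce^s}\sup_D|\sigma|^2_{dv_0}\Bigr).
\end{equation}

\begin{lemma}\label{lem:trace}
There are numbers $\eps_k\to0$ with the following property. Let $E\subset H^0(D_3,L^k)$ be finite dimensional, with a Hermitian norm $\|\cdot\|$. Put $\widetilde N_s=N_s+e^{-\Lambda s}\|\cdot\|^2$, where $e^{\Lambda/k}\ge\dim E$. Then, for all large $s$,
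\[
 \tr\bigl(\widetilde N_s^{-1}\widetilde N_{s+1/k}\bigr)\le(1+\eps_k)\,k^ne^{\Theta+n}.
\]
\end{lemma}
\begin{proof}
The trace is at most $1+\int_DB\,d\mu_{s+1/k}$, where
\[
 B(x)=\sup\bigl\{|\sigma|^2e^{-(\kappa-1)f}(x,s+1/k):\ \sigma\in E,\ \widetilde N_s(\sigma)\le1\bigr\}.
\]
By \eqref{mv}, $B\le Ck^n$ for large $s$. Also $B\le B'$, where $B'$ is the same supremum over all holomorphic sections with $N_s\le1$. Note that $B'$ does not depend on $E$. It suffices to show, for each $\eps>0$, that
\[
 \mu_{s+1/k}\{B'>(1+\eps)k^ne^{\Theta+n}\}<\eps
\]
whenever both $k$ and $s$ are large.

If not, take a failing sequence with $k,s\to\infty$, and pass to a tangent flow $Z$. Choose a compact subset of $Z_\reg$ of measure greater than $1-\eps$, and work on the corresponding subsets of $X$. There the metric $|\cdot|^2e^{-\kappa f}$ on $L^k$ has curvature
\[
 k\Ric+\kappa\ddc f=k\bigl(\omega/\tau+o(1)\bigr).
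\]
On balls of radius $r\sqrt{\tau/k}$ it converges, in suitable frames, to the standard Gaussian weight. The submean inequality on these balls, with $r\to\infty$, gives
\[
 |\sigma|^2e^{-\kappa f}(x,s)\le(1+o(1))k^nN_s(\sigma).
\]
Between the times $s$ and $s+1/k$, the logarithm of the left side changes by
\[
 \partial_s\log(e^{-f}dv)+o(1)=\tau(\Delta f-|\nabla f|^2)+o(1)=\Theta+n-f+o(1).
\]
Here we used the conjugate heat equation and \eqref{soliton}. So $B'\le(1+o(1))k^ne^{\Theta+n}$ uniformly on these subsets, a contradiction.
\end{proof}

Fix $C_1$ so large that the sets $P_s=\{f(\cdot,s)\le C_1\}$ have $\mu_s(P_s)\ge\frac12$. Then $v_s(P_s)\ge c$, and $|z|^2\le Ce^{-s}$ on $P_s$ for large $s$. Let $\mathcal S$ be a sequence of integers tending to infinity. We say that $\sigma\in H^0(D_3,L^k)$ \emph{has decay $\lambda$} if it is a locally uniform limit of sections $\sigma_s$, $s\in\mathcal S$, with
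\[
 \sup_{P_s}|\sigma_s|^2\le e^{-\lambda s+o(s)} .
\]
Decays add under multiplication. Every section of $L^k$ has decay $-nk$, and each coordinate $z_a$ has decay $1$.

\begin{lemma}\label{lem:val}
There is $w\in\Val_q$ such that $w(\sigma)\ge\lambda+kA(w)$ whenever $k\ge0$ and a section $\sigma$ of $L^k$ has decay $\lambda$.
\end{lemma}
\begin{proof}
Take $0<\eps\le1$ and finitely many nonzero sections $\sigma_j$ of positive degree, with decays $\lambda_j$. We first find $w$ with
\begin{equation}\label{finite}
 w(\sigma_j)\ge\lambda_j+k(A(w)-\eps)\qquad\text{for all }j .
\end{equation}
By taking powers, we may assume that the sections have the same degree $k$ and that $L^k$ is generated near $F_q$. Add to the list a set of generators, with decay $-nk$, and their products with the powers $z_a^{2(n+1)k}$. Then \eqref{finite} forces
\begin{equation}\label{compactset}
 A(w)\le n+1,\qquad w(\m)\ge\tfrac12 .
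\end{equation}

Choose a positive integer $N>\max\lambda_j/k$. On $D\times\C^N$ consider
\[
 \Xi=\Bigl[\sum_j|\sigma_j|^2|\zeta|^{2(k(N+\eps)-\lambda_j)}\Bigr]^{-1/k}\,d\mathrm{Leb}(\zeta).
\]
Pull this back to the product of a log resolution of $\prod\sigma_j$ with the blow-up of $0\in\C^N$. In logarithmic coordinates its density is comparable to the exponential of the piecewise linear function
\[
 \frac1k\min_j\bigl(w(\sigma_j)-b\lambda_j\bigr)+b\eps-A(w).
\]
Here $w$ runs over the monomial valuations of the chart, and $b=-\log|\zeta|^2\ge0$. For $b=0$ and $w$ nontrivial this function is negative, since the list contains generators. If no $w$ satisfies \eqref{finite}, it is also negative for $b>0$. Then $\Xi$ is integrable near $F_q\times\{0\}$, and it remains so when the exponent $-1/k$ is perturbed.

Let $\Xi_s$ be defined in the same way from the approximating sections $\sigma_{j,s}$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem~0.2]{DK}, the integrals of $\Xi_s$ over a fixed neighbourhood of $F_q\times\{0\}$ are bounded. But the integral over $P_s\times\{e^{-s}\le|\zeta|^2\le2e^{-s}\}$ is at least
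\[
 c\,e^{(N+\eps)s-o(s)}e^{-Ns}v_s(P_s)\longrightarrow\infty .
\]
This contradiction proves that \eqref{finite} has a solution.

The valuations satisfying \eqref{compactset} form a compact set. Indeed, their values on each rational function are bounded in terms of log canonical thresholds, and the conditions are closed. Each condition \eqref{finite} is closed too, by the lower semicontinuity of $A$. The finite intersection property now gives the lemma for $k\ge1$. If a function $h$ has decay $\lambda$, apply this to $h^N\sigma$ for a nonzero section $\sigma$, and let $N\to\infty$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is $w\in\Val_q$ with $\limsup_k\W_k(w)\le e^{\Theta(q)+n}$. Moreover, if $h\in\OO(D_3)$ and $\int_D|h|^2d\mu_s^q\le Ce^{-\lambda s}$ for all large integers $s$, then $w(h)\ge\lambda$.
\end{proposition}
\begin{proof}
For each $k$ and $N$, choose a finite dimensional $E\subset H^0(D_3,L^k)$ that maps onto $R_k/\m^NR_k$. Choose an integer $s_0$ beyond which Lemma~\ref{lem:trace} applies to $E$. For a large integer $s$ put $J=k(s-s_0)-1$. Take a basis $\sigma_{j,s}$ of $E$ that is orthonormal for $\widetilde N_{s_0}$ and orthogonal for $\widetilde N_{s-1/k}$, and write
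\[
 \widetilde N_{s-1/k}(\sigma_{j,s})=e^{-\lambda_{j,s}J/k}.
\]
These numbers are the squared singular values of a product of $J$ matrices, whose squared Hilbert--Schmidt norms are the traces in Lemma~\ref{lem:trace}. H\"older's inequality $\|T_1\cdots T_J\|_{2/J}\le\prod\|T_i\|_2$ for Schatten norms therefore gives
\[
 \sum_je^{-\lambda_{j,s}/k}\le(1+\eps_k)k^ne^{\Theta+n}.
\]
So the $\lambda_{j,s}$ are bounded below. They are bounded above because $\widetilde N_s\ge e^{-\Lambda s}\|\cdot\|^2$.

Choose $\mathcal S$ by a diagonal argument so that, for all $k$ and $N$, the bases converge to a basis $\sigma_j$ and $\lambda_{j,s}\to\lambda_j$. By \eqref{mv}, $\sigma_j$ has decay $\lambda_j$. The valuation of Lemma~\ref{lem:val} then satisfies
\[
 \sum_je^{A(w)-w(\sigma_j)/k}\le(1+\eps_k)k^ne^{\Theta+n}.
\]
For $\lambda\le Nw(\m)$, the codimension of $\{w\ge\lambda\}$ in $R_k$ is at most the number of $j$ with $w(\sigma_j)<\lambda$. Letting $N\to\infty$ gives $\W_k(w)\le(1+\eps_k)e^{\Theta+n}$.

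Finally, a function $h$ as in the statement has decay $\lambda$, by Lemma~\ref{lem:mean} with $k=0$ and $\kappa=b=1$.
\end{proof}

Propositions~\ref{prop:upper} and~\ref{prop:lower} prove Theorem~\ref{thm:density}.

\section{Splitting near a K-semistable fibre}\label{sec:split}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:fibre}. We compute the weighted volume, deduce that all moving limits are split shrinkers, and show that the base coordinates become linear in the limit. Take $z=(z_1,\dots,z_m)$ to be coordinates on $Y$, and put
\[
 F=F_q,\qquad d=n-m,\qquad v_F=(-K_F)^d/d!\,.
\]
For large $k$, flatness makes $R_k$ a free $\OO_{Y,q}$-module of rank $r_k=h^0(F,L^k)\sim v_Fk^d$.

\begin{lemma}\label{lem:algebra}
For $y$ near $q$ we have $\W(y)\le e^mv_F$. If $w\in\Val_q$, $h\ne0$ is a linear form in $z$, and $b=\max\{1,w(h)\}$, then
\[
 \W(w)\ge e^mv_F\cdot e^{b-1}/b .
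\]
\end{lemma}
\begin{proof}
The order of vanishing along $F_y$ has log discrepancy $m$, and for it
\[
 \W_k\le e^mk^{-n}r_k(1-e^{-1/k})^{-m}.
\]
This gives the first claim.

For the second we use basis type divisors \cite{FO,BJ}, with weights as in \cite{BLXZ}. We may assume $h=z_1$. Order the monomials $z^\alpha$ by a generic positive weight vector. Each nonzero $\sigma\in R_k$ then has an initial term $z^\alpha u$ with $u\in H^0(F,L^k)$. Let $w_\alpha(u)$ be the largest value of $w$ on sections with this initial term; it is finite by the degeneration argument below. Choose a basis $u_{\alpha,j}$ adapted to $w_\alpha$, and sections $\sigma_{\alpha,j}$ that attain these values. Let $\bar w_\alpha$ be the average of $w(\sigma_{\alpha,j})$ over $j$.

The $\sigma_{\alpha,j}$ with $w(\sigma_{\alpha,j})<\lambda$ are independent modulo $\{w\ge\lambda\}$. Together with convexity and multiplication by $z_1$, this gives
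\begin{equation}\label{count}
 \W_k(w)\ge e^{A(w)}k^{-n}r_k\sum_\alpha e^{-\bar w_\alpha/k},\qquad \bar w_{\alpha+e_1}\ge\bar w_\alpha+w(z_1).
\end{equation}

Let $\mathbb E_b$ be the expectation for the probability on $\mathbb N^m$ proportional to $e^{-(b\alpha_1+\alpha_2+\dots+\alpha_m)/k}$. Let $p_\alpha$ be these probabilities for $b=1$. For a finite set of indices $\alpha$, consider
\[
 \Gamma=\sum_\alpha\frac{p_\alpha}{kr_k}\sum_j\operatorname{div}\sigma_{\alpha,j}.
\]
Make the base change $z_i=\zeta^{c_i}z_i'$, with positive integers $c_i$ that select the same initial terms. As $\zeta\to0$, this degenerates $(X,\Gamma)$ to $\C^m\times F$ with the divisor
\[
 \sum_i\gamma_i\{z'_i=0\}+\sum_\alpha p_\alpha\Gamma_\alpha,\qquad
 \Gamma_\alpha=\frac1{kr_k}\sum_j\operatorname{div}u_{\alpha,j}.
\]
Here $\gamma_i\le\mathbb E_1(\alpha_i)/k<1$. Since $F$ is K-semistable, for each $\eps>0$ and all large $k$ the pairs $(F,(1-\eps)\Gamma_\alpha)$ are klt, whatever the bases \cite{FO,BJ}. By inversion of adjunction, $(X,(1-\eps)\Gamma)$ is klt near $F$. Therefore
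\[
 \mathbb E_1(\bar w_\alpha)/k\le A(w)+o(1).
\]

Put $\varrho_\alpha=\bar w_\alpha-b\alpha_1$. If $b>1$, then $\varrho_\alpha$ is nondecreasing in $\alpha_1$ by \eqref{count}. So in all cases
\[
 \mathbb E_b(\varrho_\alpha)/k\le\mathbb E_1(\varrho_\alpha)/k\le A(w)-b+o(1).
\]
Jensen's inequality gives
\[
 \sum_\alpha e^{-\bar w_\alpha/k}=(1+o(1))\frac{k^m}b\,\mathbb E_b\bigl(e^{(\alpha_2+\dots+\alpha_m-\varrho_\alpha)/k}\bigr)
 \ge(1+o(1))\frac{k^m}b\,e^{m-1+b-A(w)}.
\]
Insert this in \eqref{count}.
\end{proof}

By Theorem~\ref{thm:density}, for all $y$ near $q$,
\begin{equation}\label{thetaq}
 \Theta(y)\le\Theta(q)=\log v_F-d .
\end{equation}
By Lemma~\ref{lem:dini}, every sequence $y_i\to q$, $\tau_i\searrow0$ has a subsequence whose limit is a shrinker $Z$ of entropy $\Theta(q)$.

\begin{lemma}\label{lem:compact}
Every such limit is a product $Z=\C^l\times S'$ with $S'$ compact.
\end{lemma}
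\begin{proof}
If $P$ is a parallel vector field on $Z_\reg$, then $\Ric(P)=0$, and \eqref{soliton} gives $P=\nabla(2Pf)$. The parallel fields form a $J$-invariant space. So they are spanned by the gradients of the real and imaginary parts of holomorphic functions $\zeta^1,\dots,\zeta^l$ with parallel orthonormal differentials. The dual holomorphic vector fields extend to the normal space $Z$, and their local flows preserve the singular set. They have constant length, so they are complete. Hence
\[
 Z=\C^l\times S',\qquad f=|\zeta|^2+f',\qquad\int_{S'}e^{-f'}dv=1 .
\]

To bound $f'$ we use cone splitting, as in \cite{BamS}. Let $x\in Z_\reg$, and let $x_i\in X$ be the corresponding points at rescaled time $-1$. By \eqref{tail}, $y_i'=\Phi(x_i)\to q$. By \eqref{fbounds}, the potentials $\hat f_i$ of $\mu^{y_i'}$ satisfy $\hat f_i\ge-C$ and $\hat f_i(x_i)\le C$, with $C$ independent of $x$. Parabolic estimates and the strong maximum principle give a smooth subsequential limit $\hat f$ on the regular spacetime for $a\le-1$. It satisfies $\int e^{-\hat f}dv\le1$.

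The flows $\mu^{y_i'}$ also satisfy \eqref{pinch}. By Perelman's monotonicity formula, $\Ric+\nabla^2\hat f=\frac12g$ at time $-1$. So $\hat f-f$ has parallel gradient, and
\[
 \hat f=|\zeta-\zeta_0|^2+f'+c_0 .
\]
The mass bound gives $c_0\ge0$. Therefore $f'(x)\le\hat f(x)\le C$. Since $f$ is proper, $S'$ is compact.
\end{proof}

\begin{lemma}\label{lem:linear}
Along a subsequence, there are $T_i\in GL(m,\C)$ such that the components of $\zeta_i=T_i(z-z(y_i))$ converge on $Z_\reg$ to $m$ orthonormal linear functions on $\C^l$.
\end{lemma}
\begin{proof}
We use a three-circle argument in the style of \cite{DS}. Changing $\tau_i$ by a bounded factor does not change $Z$, so we may take $s_i=-\log\tau_i$ to be integers. For a linear form $h$ put
\[
 I_y(h,s)=\int_D|h-h(y)|^2d\mu_s^y+e^{-2s}|h|^2 .
\]

\emph{Step 1: compactness.} Suppose that $y_i\to q$, $s_i\to\infty$, and $I_{y_i}(h_i,s_i)$ is bounded. Apply Lemma~\ref{lem:mean} repeatedly, with $k=0$ and $\kappa=b=1$. At each time $s_i+j$, $j\ge1$, it gives $|h_i-h_i(y_i)|^2\le C_je^{f/e}$ on $D$. By \eqref{harnack}, these functions are uniformly integrable.

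A subsequence of $h_i-h_i(y_i)$ converges to a time-independent holomorphic function on the regular spacetime. By Lemma~\ref{lem:compact} it is an entire function on $\C^l$. Its Gaussian mean is zero. Indeed, if $\eta$ is a cutoff equal to $1$ on $D$, then $\Box(\eta h_i)=0$ on $D$, so the mean of $h_i-h_i(y_i)$ is $O(e^{-c/\tau}|h_i|)$. Expanding the limit in homogeneous polynomials, we get
\[
 \lim_iI_{y_i}(h_i,s_i+j)=I_\infty(j):=\sum_{\nu\ge1}c_\nu e^{-\nu j}\quad(j\ge1),\qquad c_\nu\ge0 .
\]
The term $e^{-2s}|h|^2$ contributes only to $c_2$. For $j=0$, Fatou's lemma gives $\liminf_iI_{y_i}(h_i,s_i)\ge I_\infty(0)$.

\emph{Step 2: slow decay persists.} Unless $I_\infty$ vanishes identically,
\[
 e^{-3/2}I_\infty(0)+e^{3/2}I_\infty(2)>2I_\infty(1),
\]
because $3/2$ is not an integer. Step 1 and a contradiction argument therefore give an integer $s_0$ with the following property. For $y$ near $q$ and $s\ge s_0$, if
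\begin{equation}\label{slow}
 I_y(h,s+1)>e^{-3/2}I_y(h,s),
\end{equation}
then \eqref{slow} also holds at $s+1$.

For $y=q$ and $h\ne0$, \eqref{slow} holds at some integer $s\ge s_0$. Otherwise the minimizer of Proposition~\ref{prop:lower} would have $w(h)\ge3/2$, and Lemma~\ref{lem:algebra} would give $\W(q)>e^mv_F$. The condition \eqref{slow} is open in $(y,h)$, and the unit sphere of linear forms is compact. So \eqref{slow} holds for all $h\ne0$, all $y$ near $q$, and all integers $s$ beyond a fixed one.

\emph{Step 3: the limit is linear.} If $I_{y_i}(h_i,s_i)=1$, then $I_{y_i}(h_i,s_i-j)\le e^{3j/2}$ for each $j\ge0$ and large $i$. Step 1, started at the times $s_i-j$, gives $I_\infty(0)=1$ and $I_\infty(-j)\le e^{3j/2}$. Hence $c_\nu=0$ for $\nu\ge2$, and the limit is a linear function of norm one. Apply this to an orthonormal basis for $I_{y_i}(\cdot,s_i)$ and to its linear combinations.
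\end{proof}

\section{Proof of Theorem 1.1}\label{sec:fibre}

The compact factor is now identified in the way of \cite[Sections~8 and~9]{JSB}. That paper bounds all anticanonical sections on a fibre by means of the horizontal metric estimate. We have no such estimate, and use a count of degrees instead.

\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
\emph{Step 1: the compact factor is K\"ahler--Einstein.} By Lemma~\ref{lem:linear} we can write $Z=\C^m\times Z'$, with $\zeta_i$ converging to the projection. Choose regular values $y_i'\to q$ of $\Phi$ with $\zeta_i(y_i')\to0$, and put $F_i=F_{y_i'}$. By the implicit function theorem, $F_i$ contains a graph over any given compact subset of $Z'_\reg$ when $i$ is large. The rescaled fibre metrics $h_i$ and the complex structures converge smoothly on these graphs.

Since $[h_i]=2\pi c_1(F_i)$, the normalized volume of $Z'$ satisfies $v(Z')\le v_F$. Hence $l=m$ and $Z'=S'$. By \eqref{thetaq} and Jensen's inequality,
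\[
 m+\log v_F=\int_Zf\,d\mu=m+\int_{S'}f'e^{-f'}dv\le m+\log v(S')\le m+\log v_F .
\]
So $f'$ is constant and $v(S')=v_F$. By property (c) of Section~\ref{sec:limits}, exactly as in \cite[Lemma~8.4]{JSB}, $S'$ is a $\Q$-Fano variety with a weak K\"ahler--Einstein metric of bounded potential and full mass. Thus $(-K_{S'})^d=(-K_F)^d$, and $S'$ is K-polystable by \cite{Ber}.

\emph{Step 2: lifting sections.} Divide $\Omega_{t_i}$ by the Euclidean volume form of the coordinates $\zeta_i$, and restrict to $F_i$. Up to a constant factor, the result is $\Omega'_i=e^{-u_i}h_i^d$, where
\[
 u_i=\frac{V-\psi(y_i')}{\tau_i}+\log|d\zeta_i^1\wedge\dots\wedge d\zeta_i^m|^2,\qquad \Ric(\Omega'_i)=h_i .
\]
The first term is bounded by \eqref{psi}, and the second converges to a constant on the graphs. Since $\ddc u_i=h_i-\Ric(h_i)$, a subsequence of $u_i$ converges smoothly to a bounded function on $S'_\reg$.

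Choose $r$ with $-rK_{S'}$ very ample, and let $\sigma$ be a section. Its norm is bounded. The singular set has zero capacity, so there are cutoffs $\chi_j\in C_c^\infty(S'_\reg)$ that exhaust $S'_\reg$ and have $\int|\nabla\chi_j|^2\to0$. Transplant $\chi_j\sigma$ to $F_i$. As $i\to\infty$, the squared $L^2(\Omega'_i)$-norm of its $\bar\partial$ is at most $C\int|\nabla\chi_j|^2+o(1)$.

H\"ormander's estimate holds for $-rK_{F_i}$ in the norm $\int|\cdot|^2_{\Omega'_i}\Omega'_i$, with constant $1/(r+1)$. Correcting the transplanted sections and taking a diagonal sequence, we obtain holomorphic sections on $F_i$ that converge smoothly to $\sigma$ on the graphs.

\emph{Step 3: $S'$ is a flat limit.} Lift a basis of $H^0(S',-rK_{S'})$. This gives rational maps $\varphi_i:F_i\dashrightarrow\PP^N$ that converge on the graphs to the embedding of $S'$. Let $\omega_{FS}$ represent the hyperplane class. The number $\int\varphi_i^*\omega_{FS}^d$ is an integer and is at most $r^d(-K_F)^d$. As $-K_{F_i}$ is ample, equality holds only if there are no base points. On the other hand, Fatou's lemma gives
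\[
 \liminf_i\int\varphi_i^*\omega_{FS}^d\ge r^d(-K_{S'})^d=r^d(-K_F)^d .
\]
So for large $i$ the map $\varphi_i$ is a finite morphism, and the cycle $\varphi_{i*}[F_i]$ has the same degree as $S'$. Every limit of these cycles contains $S'$, and therefore equals $[S']$. In particular $\varphi_i$ is birational onto its image.

A Hilbert scheme limit of the images is generically reduced, with normal support $S'$. Join it by a curve to the locus of integral subschemes. Hironaka's lemma \cite[Lemma~III.9.12]{Har} then shows that the limit is $S'$ itself. Normality is open, so $\varphi_i$ is an embedding for large $i$. Thus $F_i\to S'$ in a Hilbert scheme.

\emph{Step 4: $S'\cong S$.} A relative pluri-anticanonical embedding near $q$ shows that also $F_i\to F$ in a Hilbert scheme. The pairs of Hilbert points that represent isomorphic smooth Fano manifolds, with these two polarizations, form a constructible set. Its closure contains $([F],[S'])$. Choose a curve through this point and make a finite base change. We obtain two flat families over a pointed smooth curve, isomorphic away from the marked point, with central fibres $F$ and $S'$.

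The central fibres are normal and irreducible. So in each family the linear equivalence between $\OO(1)$ and a multiple of the relative anticanonical divisor extends across the marked point, as in \cite[Proposition~8.9]{JSB}. Both families are therefore $\Q$-Gorenstein. By \cite[Theorem~1.1]{BX}, K-semistable central fibres of two such families have the same K-polystable degeneration. Hence $S'\cong S$. The K\"ahler--Einstein metric is unique up to automorphisms \cite{BBEGZ}. All subsequential limits therefore agree, which proves (1).

\emph{Step 5: curvature and diameter.} Suppose that $S$ is smooth. Then so are $F$ and the nearby fibres, and the convergence is smooth everywhere. The set $\{\zeta_i=0\}$ contains a graph over all of $S$. This graph is open and closed in the connected fibre $F_{y_i}$, so it is the whole fibre; compare \cite[Lemma~9.3]{JSB}. Hence $\tau_i\sup_{F_{y_i}}|\Rm|$ is bounded at time $1-\tau_i$, and the rescaled intrinsic diameter of $F_{y_i}$ tends to that of $S$. If (2) failed on every neighbourhood of $q$, there would be a sequence $y_i\to q$, $\tau_i\to0$ contradicting this.

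Conversely, if \eqref{typeI} holds near $F_q$, noncollapsing makes the tangent flow smooth. Then $S$ is smooth. This proves (3).
\end{proof}

\section{Proof of Theorem 1.2}\label{sec:cone}

We construct one initial metric whose flow stays close to $Z_*$, and then deform it to $\omega_0$. Theorem~\ref{thm:density} keeps the density fixed during the deformation, and $Z_*$ is isolated among the possible limits. All flows in this section have singular time $1$ and contraction $\Phi$, and they carry the measure $\mu^q$.

Let $\Theta_*$ be the entropy of $Z_*$. By \cite[Section~5, Proposition~5.9]{SZ}, the valuation defined by the soliton vector field has weighted volume $e^{\Theta_*+n}$ in the normalization \eqref{Wdef}. So Theorem~\ref{thm:density} gives, for every such flow,
\begin{equation}\label{thetastar}
 \Theta(q)\le\Theta_* .
\end{equation}

Call a flow \emph{$\eps$-close at $s$} if there is an embedding of $\{f_*\le1/\eps\}\subset Z_*$ into $X$ with the following property. After rescaling by $e^s$, the pulled-back data $(g,J,f)$ differ from those of $Z_*$ by less than $\eps$ in $C^{\lceil1/\eps\rceil}$, for rescaled times $a\in[-2,-\frac12]$.

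Fix a large $\Lambda$. Then $f_*$ is strictly plurisubharmonic and has no critical points on $\{f_*\ge\Lambda-1\}$, and large balls centred on the shell $\{|f_*-\Lambda|\le1\}$ are almost Euclidean. For small $\eps$, Perelman's pseudolocality theorem \cite[Section~10]{Per} shows that an $\eps$-close flow satisfies, after rescaling,
\begin{equation}\label{shell}
 |\Rm|\le1\quad\text{on the unit ball about each point of the shell, for }-1\le a<0 .
\end{equation}

\begin{lemma}\label{lem:isolated}
There is $\eps>0$ such that any shrinker $Z$ which arises as in Section~\ref{sec:limits}, from flows that are $\eps$-close at $-\log\tau_i$, is holomorphically isometric to $Z_*$.
\end{lemma}
\begin{proof}
The embedded regions converge into $Z_\reg$. By \eqref{shell}, the worldlines through the shell remain regular up to $a=0$. In a shrinker, worldlines are trajectories of $\nabla f$. So the trajectories leaving the level $\{f=\Lambda\}$ of this region stay in $Z_\reg$ for all flow times $b\ge0$, and satisfy $|\Rm|\le e^{-b}$. Since $|\nabla f|^2=f-R-\Theta$, the function $f$ is comparable to $e^b$ along them.

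The union of these trajectories with the region they enclose is open in $Z_\reg$. On it $f$ is proper and $|\nabla f|^2\le f+C$, so it is complete. It is therefore all of $Z$. Thus $Z$ is smooth and asymptotically conical. Its exceptional set is compact and invariant under $\nabla f$, so it lies in $\{f\le\Lambda\}$.

The domain $K=\{f_*\le\Lambda+1\}$ is strongly pseudoconvex, and $H^1(K,TZ_*)=H^1(Z_*,TZ_*)=0$. By Hamilton's theorem \cite{Ham}, every complex structure on $K$ sufficiently close to the given one is induced by an embedding $K\to Z_*$ close to the inclusion. So, for small $\eps$, the germs of $Z$ and $Z_*$ along their exceptional sets are isomorphic.

We next make this isomorphism global. Let $\widehat R_k$ be the $\m$-adic completion of $R_k$ for the common germ. The two soliton vector fields generate two tori of graded automorphisms of $\bigoplus_k\widehat R_k$. The group of all such automorphisms is a projective limit of linear algebraic groups with unipotent kernels. Its maximal tori are conjugate, so we may assume that the two tori commute. Each has finite dimensional weight spaces in every $\widehat R_k$, and hence they have the same finite vectors. These vectors form the anticanonical ring of $Z$, and also that of $Z_*$. Taking $\operatorname{Proj}$ shows that $Z$ and $Z_*$ are biholomorphic.

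By Esparza's theorem \cite{Esp}, a complex manifold carries at most one asymptotically conical shrinker, up to biholomorphism. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:glue}
There are initial metrics $\omega_0^j$ whose flows, together with their measures $\mu^{q,j}$, converge smoothly to the flow of $Z_*$ on $0<t<1$. Their Nash entropies satisfy $\liminf_j\N_q^j(\frac14)\ge\Theta_*$.
\end{lemma}
\begin{proof}
\emph{Step 1: gluing.} Shrinking the chart, identify $D_3$ with a neighbourhood of $E_*$. On the model flow put
\[
 V_*=\tau(f_*-\Theta_*-n),\qquad \Omega_*(t)=e^{-V_*/\tau}dv_t .
\]
Then $\partial_tV_*=n-\tau R$ and $\Ric(\Omega_*(t))=\omega_*(t)/\tau$. Away from $E_*$, the metrics $\omega_*(t)$ converge to the cone metric as $t\to1$, and $V_*$ converges to a positive function.

Fix a small $c>0$ and times $t_j\to1$. Choose $\Lambda_j\to\infty$ so fast that the regularized minimum $\Omega^j$ of
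\[
 \Omega_*(t_j)\qquad\text{and}\qquad e^{-\Lambda_j(\rho-c)}\Omega_0
\]
equals the first form on $\{\rho\le c/2\}$ and the second on $\{2c\le\rho\le3c\}$. Let $\omega_0^j$ be $\Ric(\Omega^j)$ on $\{\rho\le3c\}$ and $\omega_0+\Lambda_j\theta$ elsewhere. This K\"ahler metric lies in the class $2\pi c_1(X)+(1+\Lambda_j)[\theta]$. For large $j$ it dominates $\omega_0$ outside $\{\rho<c/2\}$.

By self-similarity, the regions $(\{\rho<c/2\},\omega_0^j)$ are holomorphically isometric to an exhaustion of $(Z_*,\omega_*(0))$. We identify them with it. The local curvature bound of \cite{Lu} and Shi's estimates give, for a definite time, a complete limit flow of bounded curvature. By uniqueness \cite{CZ}, it is the model flow. Repeating this argument gives smooth convergence on compact subsets of $Z_*\times[0,1)$.

\emph{Step 2: locating the measures.} Let $V^j$ be the potential of the $j$-th flow with initial value $\log(dv_0^j/\Omega^j)$. Then $V^j\to V_*$ on compact sets. Moreover, $V^j(0)\to\infty$ uniformly on $\{c/2\le\rho\le3c\}$, and $V^j(0)\ge\Lambda_j(\rho-c)-C$.

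The function $V^j-(1+\Lambda_j)\rho$ extends to $X$ as the supersolution $U$ of \eqref{U}, and its initial value is at least $-\Lambda_jc-C$. Hence $V^j\ge\Lambda_j(\rho-c)-C$ at all times. So $G_j=\min\{V^j,\Lambda_jc\}$ extends by a constant to a supersolution of the heat equation on $X$, with $G_j\ge-C$. Given $t<1$ and $C'$, the minimum principle outside a large compact subset of $Z_*$ shows that $G_j(t)\ge C'$ there for large $j$.

The integral $\int G_j\,d\mu_t^{q,j}$ is nondecreasing in $t$. Its limit is at most the terminal value of $V^j$ on $F_q$. Since $R\ge-2n$ for $t\ge\frac12$, this value is at most $V^j(x,t')+C(1-t')$ for $x\in E_*$ and $t'\ge\frac12$. Also $V_*(x,t')\le C(1-t')$. Letting $j\to\infty$ and then $t'\to1$, we obtain
\[
 \limsup_j\int G_j\,d\mu_t^{q,j}\le0 .
\]
So the measures are tight. They subconverge smoothly to a conjugate heat flow $\mu$ on $Z_*$ with $\int V_*\,d\mu_t\le0$. As $f_*$ grows quadratically, $\mu_t$ is within $W_1$-distance $C\sqrt\tau$ of the soliton measure. By monotonicity of this distance, the two flows coincide.

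\emph{Step 3: entropy.} At $\tau=\frac14$, \cite[Theorem~7.1]{BamH} gives $f^j\ge\N_q^j-C$. Hence, for compact $K\subset Z_*$,
\[
 \N_q^j+n\ge\int_Kf^j\,d\mu^{q,j}+(\N_q^j-C)\,\mu^{q,j}(X\setminus K).
\]
Let $j\to\infty$, and then let $K$ exhaust $Z_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Take $\eps$ as in Lemma~\ref{lem:isolated}. By \eqref{thetastar} and Lemma~\ref{lem:glue}, $\N_q^j(\tau)\to\Theta_*$ uniformly for $0<\tau\le\frac14$.

We claim that, for large $j$, the $j$-th flow is $\eps$-close at every integer $s\ge2$. For each fixed $s$ this follows from Lemma~\ref{lem:glue}. If the claim fails, then along a subsequence the first failures occur at integers $s_j+1\to\infty$. The flows rescaled at $s_j$ satisfy \eqref{pinch}, so by Lemma~\ref{lem:isolated} they converge smoothly to $Z_*$. They are then $\eps$-close at $s_j+1$, a contradiction.

Fix such a $j$, and consider the initial metrics $(1-u)\omega_0+u\omega_0^j$ for $u\in[0,1]$. Their flows have singular time $1$ and contraction $\Phi$. By Theorem~\ref{thm:density}, they all have the same density at $q$. Lemmas~\ref{lem:dini} and~\ref{lem:isolated} therefore give an integer $s_0\ge2$ such that, for all $u$ and all $s\ge s_0$,
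\[
 \text{$\eps$-close at $s$}\quad\Longrightarrow\quad\text{$\eps/2$-close at $s$ and $\eps$-close at $s+1$.}
\]
By the continuity in Lemma~\ref{lem:heat}, the set of $u$ whose flow is $\eps$-close at $s_0$ is open and closed. It contains $u=1$, so it contains $u=0$. The original flow is thus $\eps$-close at every integer $s\ge s_0$. By Lemma~\ref{lem:isolated}, all its tangent flows over $q$ equal $Z_*$.

It remains to prove \eqref{typeI}. Increase $\Lambda$ so that it exceeds the constant in \eqref{fbounds}, and choose $t_0$ close to $1$. For $t\ge t_0$, \eqref{fbounds} places the set $\{f(\cdot,t)\le\Lambda\}$ inside the region where the rescaled flow is close to $Z_*$. So $|\Rm|\le C/\tau$ on this set.

The set $\{f(\cdot,t_0)<\Lambda\}$ is a neighbourhood of $F_q$. Let $x$ lie in it, and suppose that $f(x,t)>\Lambda$ at some $t>t_0$. Then $f(x,t')=\Lambda$ for some $t'\in(t_0,t)$. By \eqref{shell}, applied at time $t'$,
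\[
 |\Rm|(x,t)\le\frac1{1-t'}\le\frac1{1-t}.
\]
This proves \eqref{typeI} near $F_q$.
\end{proof}

\end{document}
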